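# Partial symmetry, Renner monoids and Kazhdan–Lusztig positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite real reflection group and an invariant polyhedral cone determine an inverse monoid of partial symmetries. We attach Kazhdan–Lusztig polynomials to every such monoid, and prove that they and their inverses have non-negative coefficients. The group need not be crystallographic, nor the cone rational. The result contains the positivity theorems of Karu for polytopes and of Elias and Williamson for finite Coxeter groups, and its proof uses neither.

## Introduction

The Kazhdan–Lusztig polynomials of a Weyl group lead two lives. They are the output of a recursion that makes sense for any Coxeter group [KL1], and they record the local intersection cohomology of Schubert varieties [KL2]. The $g$-polynomials of rational polytopes behave in the same way, with toric varieties supplying the geometry. In both stories the coefficients stay non-negative when the varieties disappear, by theorems of Elias and Williamson [EW] and of Karu [K]. The two theories have so far been separate: Braden and Proudfoot [BP] point out that even their basic local construction has no uniform description.

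Schubert varieties and toric varieties meet inside a reductive algebraic monoid, whose $B\times B$-orbits are indexed by its Renner monoid. Everitt and Fountain [EF], in setting up a theory of partial mirror symmetry to extend that of reflection groups, described the Renner monoid of a reductive monoid with zero in elementary terms. It consists of the restrictions of the Weyl group to the faces of a cone. This description makes sense for any finite reflection group and any invariant cone, and usually there is then no algebraic monoid at all. Does Kazhdan–Lusztig positivity survive?

We prove that it does (Theorem 1). The reason is a local form of the Hodge–Riemann relations for these monoids (Theorem 2).

The Hecke algebras of Renner monoids are due to Solomon, Putcha and Godelle [So, Pu, G]. Putcha defined Kazhdan–Lusztig polynomials inside a single $W\times W$-orbit, and Aker, Can and Taşkın [ACT] found recurrences for the corresponding $R$-polynomials. Springer [Sp] worked across the orbits of the wonderful compactification, whose cones are simplicial; see also Chen and Dyer [CD] and Oloo [O]. Brion and Joshua [BJ] computed the intersection cohomology of reductive varieties. When a variety exists, positivity is accessible by the method of [KL2]. What is new here is the general case, where reflections interact with a non-simplicial cone and there is no geometry.

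Our sheaves combine those of Braden and MacPherson [BM] with those on fans [BBFK, BL], and our translation functors are modelled on Fiebig's [F]. Factoring a Lefschetz operator through a differential is an idea from [EW, Wi]. Tracking signatures across walls goes back to McMullen [M]; compare the signature formulas of [Wo, GGZZ]. In place of the usual deformation arguments we use an identity suggested by the Bochner proof of the Alexandrov–Fenchel inequality [SvH]. A different general approach to combinatorial Hodge theory is [AHL].

The main theorem is stated in §1 and illustrated in §2. The combinatorics is in §3. We construct the sheaves in §4 and their duality in §5, and compute signatures and resolutions in §6. The proof is completed in §7, and §8 collects some complements.

## 1. The monoid of a cone and its polynomials

Let $W$ be a finite reflection group on a Euclidean space $V$, with a root system $\Phi$ of unit vectors and a positive system $\Phi^+$. Let $\sigma$ be a $W$-invariant convex polyhedral cone spanning $V$.

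**Definition 1.** The *monoid of $\sigma$* is $M=\{w|_\tau : w\in W,\ \tau\text{ a face of }\sigma\}$, under composition of partial maps.

This is the monoid $M(W,\mathcal F(\sigma))$ of [EF, §7]. We identify $x=w|_\tau$ with its graph $\{(wv,v):v\in\tau\}$, a cone in $E=V\oplus V$. If $L_x$ is its span, then $x=L_x\cap(\sigma\times\sigma)$. An inclusion $y\subseteq x$ means that $y$ is a restriction, equivalently a face, of $x$.

The group $W\times W$ acts on $E$ and permutes these cones. Let $\Psi$ be its root system, with positive roots $(-\beta,0)$ and $(0,\beta)$ for $\beta\in\Phi^+$. From now on, roots and simple reflections are those of $\Psi$, and $\gamma(p)$ denotes the inner product. The *length* of $y\in M$ is
$$l(y)=\dim y+\max_{p\in y}k(p),\qquad k(p)=\#\{\gamma\in\Psi^+:\gamma(p)>0\}.$$

A root is *orthogonal* to $y$ if it vanishes on $y$, *internal* if it takes both signs on $y$, and *external* otherwise. A reflection that fixes a relative interior point of a face preserves that face. So the internal roots of $y=w|_\tau$ are the $(w\beta,0)$ and $(0,\beta)$ with $\beta\in\Phi\cap\operatorname{span}\tau$. We call these two *partners*, and write $\gamma'$ for the partner of $\gamma$. Partners agree on $y$, and satisfy $\gamma+\gamma'\in L_y$ and $s_\gamma y=s_{\gamma'}y$.

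**Definition 2.** A positive root is an *ascent* of $y$ if it is external and $\le0$ on $y$, or internal with a negative partner. The *Bruhat graph* has vertex set $M$, a *reflection edge* $y\to s_\gamma y$ for each ascent $\gamma$, and a *facet edge* $y\to z$ whenever $y$ is a facet of $z$. An element with no ascents is *dominant*.

An internal ascent $\gamma$ and the ascent $-\gamma'$ give the same edge, which is counted once. If $\gamma$ is not orthogonal to $y$, then $y$ and $s_\gamma y$ are joined in exactly one direction.

By Lemma 1 below, the edges generate a partial order $\le$, and every non-dominant $y$ has $y<sy$ for some simple reflection $s$. Define polynomials $R_{y,z}(q)$ by descending induction on $l(y)$.

**(R1)** If $y$ is dominant, then $R_{y,z}=(q-1)^nq^{l(z)-l(y)-n}$ when $z\supseteq y$, where $n=\dim z-\dim y$. Otherwise $R_{y,z}=0$.

**(R2)** If $s$ is simple and $y<sy$, then
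$$R_{y,z}=\begin{cases}R_{sy,sz}& sz>z,\\ qR_{sy,sz}+(q-1)R_{sy,z}& sz<z,\\ qR_{sy,z}& sz=z.\end{cases}$$

Inside one orbit, (R2) is a rearrangement of the recurrence in [ACT].

**Theorem 1.** *The $R_{y,z}$ do not depend on the choices in* (R2). *There are unique polynomials $P_{y,x}$, for $y\le x$, with $P_{x,x}=1$, with $\deg P_{y,x}<\frac12(l(x)-l(y))$ for $y<x$, and with*
$$q^{l(x)-l(y)}P_{y,x}(q^{-1})=\sum_{y\le z\le x}R_{y,z}(q)P_{z,x}(q).$$
*Moreover:*

1. *$P_{y,x}$ has non-negative coefficients and constant term $1$.*
2. *$P_{y,x}-P_{z,x}$ has non-negative coefficients whenever $y\le z\le x$.*
3. *The inverse of the matrix $(P_{y,x})$ has entries $(-1)^{l(x)-l(y)}Q_{y,x}$, where $Q_{y,x}$ has non-negative coefficients.*

## 2. Three examples

**No cone.** If $\sigma=V$ then $M=W$, and $l$ is the Coxeter length plus a constant. Only the longest element $w_0$ is dominant, and the $P_{y,x}$ are the polynomials of [KL1].

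**No reflections.** If $W=1$ then $M$ is the face lattice of $\sigma$, and $R_{y,z}=(q-1)^{\dim z-\dim y}$. The $P_{y,x}$ are the $g$-polynomials of the duals of its intervals [Pr].

**A polygon.** Let $W$ be dihedral of order $2m$ and $\sigma$ the cone on a regular $m$-gon. Rules (R1) and (R2) give $\sum_zR_{y,z}=q^{l(w_0)-l(y)}$ for $y\neq0$, so $P_{y,w_0}=1$ for these $y$. With $[m]=1+q+\dots+q^{m-1}$, we also have
$$\frac1{q-1}\sum_{z\ne0}R_{0,z}=[m]^2(1-q+q^3)+q^m(q^2-1)(q^m-1).$$
Hence $P_{0,w_0}=1+q^3+q^4+\dots+q^{m-1}$. For $m=3$ the monoid is the symmetric inverse monoid $\mathcal I_3$, and the polynomial is $1$. For $m=4$ we have the square cone of [EF, §7]. For $m=5$ the polynomial is $1+q^3+q^4$, and there is no algebraic monoid.

## 3. The Bruhat graph

Call a relative interior point $p$ of $y$ *generic* if only the roots orthogonal to $y$ vanish at $p$. Call it *good* if, in addition, the positive internal roots of the second factor are positive at $p$. The reflections in these roots preserve the domain of $y$, so the good points form a non-empty open subset of $y$.

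At a generic point, an internal set $\{\pm\gamma,\pm\gamma'\}$ contributes $1$ to $k(p)$ if exactly one of $\gamma,\gamma'$ is a positive root. Otherwise it contributes $0$ or $2$, and $2$ when $p$ is good. Thus $k$ has constant parity on generic points and attains its maximum at good ones.

Each edge $e:y\to z$ has a *weight* $\omega_e=\omega_{yz}$. For a reflection edge this is the ascent, which is well defined modulo $L_y$. For a facet edge it is the unit vector of $L_z\cap L_y^\perp$ that is non-negative on $z$. In both cases $L_y+L_z=L_y\oplus\mathbb R\omega_e$. The *weights at $y$* are those of the edges leaving $y$, and the *wall* of $e$ is the hyperplane $\omega_e=0$ in $L_y^\perp$.

**Lemma 1.**

1. *$L_y$ contains no root, and a root in $L_y+\mathbb R\gamma$ is $\pm\gamma$ or, for internal $\gamma$, $\pm\gamma'$. The weights at $y$ are pairwise non-proportional modulo $L_y$. For an edge $y\to z$, no weight at $z$ vanishes on its wall, and a root $\delta$ does so only if $z=s_\delta y$.*
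2. *If $y\to z$ is a reflection edge and $p\in y$, then $z=s_\gamma y$ for an ascent $\gamma$ with $\gamma(p)\le0$. If $p$ is good, the positive roots that are negative at $p$ correspond bijectively to the reflection edges leaving $y$.*
3. *Length increases along edges, and $l(z)-l(y)\ge\dim z-\dim y$ if $y\subseteq z$. A non-dominant element has a simple ascent.*
4. *If $s$ is simple, then $sy=y$ or $l(sy)=l(y)\pm1$. Also, $s$ carries each edge $y\to z$ with $z\ne sy$ to an edge $sy\to sz$, and its weight to the weight of that edge.*
5. *No three facet weights at $y$ are coplanar.*

*Proof.* The first sentence of (1) holds because $L_y$ is the graph of an isometry. The rest of (1) follows, as $L_z$ determines $z$. For (2), note that $\gamma$ and $-\gamma'$ take opposite values on $y$, and that at a good point every internal root has the sign of the second-factor member of its pair.

For (3) and (4), use (2) and the standard facts that $k(s_\gamma p)>k(p)$ when $\gamma>0$ and $\gamma(p)<0$, and that a simple reflection permutes the positive roots other than its own.

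For (5), a facet weight at $w|_\tau$ has two components of equal length. They span extreme rays of the pointed cones obtained by projecting $\sigma$ along $w\tau$ and along $\tau$. Of three coplanar weights, one would be a positive combination of the other two, and extremality would make all three equal. ∎

Let $\preceq$ be the order on each orbit of $W\times W$ in $E$ generated by $p\prec s_\gamma p$, for $\gamma>0$ with $\gamma(p)<0$. By Lemma 1(2), if $y\le z$ then each $p\in y$ satisfies $p\preceq p'$ for some $p'\in z$. The good points of a dominant $y$ are maximal for $\preceq$ and span $L_y$. Hence
$$\{z:z\ge y\}=\{z:z\supseteq y\}\quad\text{for dominant }y.\tag{1}$$

**Lemma 2.** *If $p\preceq p'$, then $p'-p$ is a non-negative combination of the positive roots that are negative at $p$.*

*Proof.* Induct on the number of these roots. If there are none, then $p'=p$. Otherwise one of them is a simple root $\alpha$, with reflection $s$. Let $p''$ be the larger of $p'$ and $sp'$, so that $sp\preceq p''$ by the lifting property. Applying $s$ to the statement for $sp\preceq p''$ shows that $sp''-p$ is such a combination. Finally, $p'\in sp''+\mathbb R_{\ge0}\alpha$. ∎

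Call $\xi\in L_y^\perp$ *admissible at $y$* if it is positive on the ascents of $y$ and on the positive roots orthogonal to $y$. If $s$ is simple and $y<sy$, then $s\xi$ is admissible at $sy$. Fix a good point $p_x$ of every $x\in M$.

**Lemma 3.**

1. *There is an admissible $\xi_y$ that is positive on all the weights at $y$, and on $p_x$ for every $x>y$.*
2. *If $z\supseteq y$ and $\xi\in L_z^\perp$ is admissible at $y$, then it is admissible at $z$.*

*Proof.* (1) Let $y=w|_\tau$. Choose $\zeta\in E$ that is non-negative on $\sigma\times\sigma$, vanishes there exactly on the face $w\tau\times\tau$, and is fixed by the stabilizer of that face. It vanishes on orthogonal and internal roots, and is positive on facet weights. It is positive on an external ascent $\gamma$, because $s_\gamma p_y\in p_y+\mathbb R_{>0}\gamma$ lies outside that face.

Let $\xi'$ be the sum of the positive roots orthogonal to $y$. Let $\xi''$ be the sum of the $\gamma-\gamma'$ over the positive internal roots $\gamma$ of the first factor. For small $\varepsilon>0$, the vector $\xi_y=\zeta+\varepsilon(\xi'+\xi'')$ is admissible and positive on all the weights.

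If $x>y$, then $\zeta(p_x)>0$ unless $x$ has the same domain and image as $y$. In that case a path from $y$ to $x$ has only reflection edges. They are all internal, since an external one moves the barycentre of (image)$\times$(domain) by a positive multiple of a positive root. Write $p_x=(xv,v)$. At each vertex $z$ of the path the point $(zv,v)$ is good, and the next edge adds to it a positive multiple of a positive internal root of the first factor. So $\xi''(p_x)>0=\xi'(p_x)$.

(2) Let $\gamma$ be an ascent of $z$, or a positive root orthogonal to $z$. If $\gamma\le0$ on $y$, then $\xi(\gamma)>0$. If not, then $\gamma$ is internal for $z$, and $-\gamma'$ is an ascent of $y$. So $\xi(\gamma)=\xi(-\gamma')>0$. ∎

For admissible $\xi$ lying on no wall, put
$$\Omega(y,\xi)=\{z\supseteq y:\ \xi<0\text{ on }z\setminus y\}.$$
These are the extensions of $y$ in which all the facet weights at $y$ are negative on $\xi$.

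Suppose that an admissible $\xi_0$ lies on just one wall, that of a facet edge $y\to z$. Let $\xi_\pm$ be nearby vectors on its positive and negative sides. Every facet weight at $z$ is proportional modulo $L_z$ to another one at $y$, so $\xi_0$ lies on no wall at $z$. We have
$$\Omega(y,\xi_-)=\Omega(y,\xi_+)\sqcup\Omega(z,\xi_0).\tag{2}$$

**Lemma 4.** *If $y\le z\le z'$ and $z'\in\Omega(y,\xi)$, then $z\in\Omega(y,\xi)$.*

*Proof.* For good $p\in y$ we have $p\preceq p'\preceq p''$ with $p'\in z$ and $p''\in z'$. Since $\xi(p'')\le0=\xi(p)$, Lemma 2 gives $p''=p$. So $z$ contains $y$, as does every vertex on a path from $z$ to $z'$.

It remains to pass backwards along one edge $z_1\to z_2$ of this path, which is clear for a facet edge. The ascents defining a reflection edge are orthogonal to $y$, because both ends extend $y$. By Lemma 1(2), each $p\in z_1\setminus y$ is reflected to some $p+c\gamma\in z_2\setminus y$, with $c\ge0$ and $\xi(\gamma)>0$. Thus $\xi(p)<0$. ∎

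## 4. Sheaves

Let $A$ be the ring of polynomial functions on $E$, with linear functions in degree $2$ and graded maximal ideal $\mathfrak m$. Let $A_y=A/(L_y)$ be the ring of polynomial functions on $L_y^\perp$.

**Definition 3.** A *sheaf* $\mathcal F$ consists of finitely generated graded free $A_y$-modules $\mathcal F_y$, and graded $A$-linear maps
$$\rho_e:\mathcal F_y\to\mathcal F_e:=\mathcal F_z/L_y\mathcal F_z$$
for the edges $e:y\to z$. A *section* over a set of vertices is a family of elements that is compatible along the edges in the set. Let $N_y\subseteq\bigoplus_e\mathcal F_e$, summed over the edges leaving $y$, be the image of the sections over $\{z>y\}$. The sheaf is *pure* if $(\rho_e)_e$ has image exactly $N_y$, for all $y$. Its kernel $C_y$ is the *costalk*.

For pure sheaves, sections and morphisms over an upper set extend to all of $M$, one vertex at a time. In particular each $\rho_e$ is onto.

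For an order-convex set $\Omega$, let $\Gamma_\Omega$ be the module of sections, over the upper set generated by $\Omega$, that vanish off $\Omega$. If $\Omega'$ is a lower subset of $\Omega$, then
$$0\to\Gamma_{\Omega'}\to\Gamma_\Omega\to\Gamma_{\Omega\setminus\Omega'}\to0\tag{3}$$
is exact. So $\Gamma_\Omega$ is filtered by the $C_z$ with $z\in\Omega$. If $y$ is dominant, (1) shows that $\mathcal F_y$ is the module of sections over $\{z\supseteq y\}$, and so is filtered by the corresponding $C_z$.

The *centred degree* of $a\in\mathcal F_y$ is $|a|=\deg a+l(y)$. Degrees in stalks and costalks are centred unless we say otherwise. We write $t^kK$ for $K$ with its degrees raised by $k$.

Define a pure sheaf $\mathcal E^x$ as follows. It vanishes at $y\not\le x$, and its stalk at $x$ is $A_x$, generated in centred degree $0$. At $y<x$ its stalk is the minimal free cover of $N_y$, so that $C_y\subseteq\mathfrak m\mathcal E^x_y$.

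### 4.1 Translation

Fix a simple root $\alpha$ with reflection $s$, and a pure sheaf $\mathcal F$. Write ${}^sK$ for a module $K$ with its $A$-action twisted by $s$. Put
$$(\theta\mathcal F)_y=\{(a,b)\in\mathcal F_y\oplus{}^s\mathcal F_{sy}:\ a,b\text{ agree along the edge joining }y,sy\},$$
with uncentred degrees lowered by $1$. When $sy=y$, agreement means $a\equiv b$ modulo $\alpha$. Interchanging the coordinates identifies $(\theta\mathcal F)_y$ with ${}^s(\theta\mathcal F)_{sy}$.

Let $\Gamma$ be the module of global sections of $\mathcal F$. Map $A\otimes_{A^s}\Gamma$ to $(\theta\mathcal F)_y$ by $f\otimes n\mapsto(fn_y,s(f)n_{sy})$. The elements $\alpha\otimes n\pm1\otimes\alpha n$ go to $(2\alpha n_y,0)$ and $(0,-2\alpha n_{sy})$, and it follows that the map is onto.

On an edge $y\to sy$, let $\rho$ interchange the coordinates. On any other edge $y\to w$, let it act coordinatewise. This makes sense: $\alpha$ is non-zero on the wall, so $(\theta\mathcal F)_w/L_y$ embeds in the sum of the two edge modules, and the required images are supplied by $A\otimes_{A^s}\Gamma$.

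The elements of $A\otimes_{A^s}\Gamma$ are now sections of $\theta\mathcal F$. The first projection $\theta\mathcal F\to t^{-1}\mathcal F$ is a morphism, and so is $\eta:t\mathcal F\to\theta\mathcal F$, $a\mapsto(\alpha a,0)$.

**Proposition 1.** *The sheaf $\theta\mathcal F$ is pure. For $y<z=sy$ there are exact sequences, natural in $\mathcal F$,*
$$0\to t\mathcal F_z\xrightarrow{\eta}(\theta\mathcal F)_z\to{}^s\mathcal F_y\to0,$$
$$0\to{}^sC_y\to C_z(\theta\mathcal F)\to t^{-1}C_z\to0,$$
$$0\to tC_y\xrightarrow{\eta}C_y(\theta\mathcal F)\to{}^sC_z\to0.$$
*For $y=sy$, and $K$ the stalk or costalk at $y$, the sequence $0\to tK\xrightarrow{\eta}K(\theta\mathcal F)\to t^{-1}\,{}^sK\to0$ is exact.*

*Proof.* The first and last sequences are immediate, as $\alpha$ is a non-zero-divisor on the relevant edge modules. They show that the stalks are free. In the second, an element of $C_z$ extends by zero to a section over $\{w>y\}$ and then to $y$, which gives surjectivity. The third follows from the second, since $C_y(\theta\mathcal F)=\alpha\cdot{}^sC_z(\theta\mathcal F)$.

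For purity, list the $s$-orbits by decreasing $l(y)+l(sy)$, with the upper element of each orbit first. By Lemma 1(4) every initial segment $U$ is an upper set. It suffices, by induction along the list, to show that each section over $U$ comes from $A\otimes_{A^s}\Gamma$.

Let $U$ be $s$-stable. The first coordinates of the section form a section of $\mathcal F$. Subtracting some $1\otimes n$, we may assume that the section is $(0,b_y)_y$. The conditions along the edges $y\to sy$, and at the fixed vertices, give $b_y=\alpha n'_{sy}$ with $n'$ compatible along those edges. It is compatible along the others because $\alpha$ can be cancelled there. Extending $n'$ to $\Gamma$, our section is a multiple of $\alpha\otimes n'-1\otimes\alpha n'$.

If instead $U=U'\cup\{z\}$ with $U'$ stable, we may assume that the section vanishes on $U'$. Interchanging the coordinates of its value at $z$ extends it to the stable set $U\cup\{sz\}$. ∎

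The next five propositions are proved in the same way, by descending induction on $l(y)$ for all sheaves at once. A dominant $y$ is treated directly. Otherwise $y<sy$ for some simple $s$, and we pass from $\mathcal F$ at $y$ to $\theta\mathcal F$ at $sy$.

### 4.2 Freeness and ranks

**Proposition 2.** *For pure $\mathcal F$, every $\Gamma_{\Omega(y,\xi)}$ is free over $A_y$. In particular, taking $\xi=\xi_y$, the costalks are free.*

*Proof.* Put $\Omega=\Omega(y,\xi)$, and suppose that $y<sy$. By Lemma 4 no element of $\Omega$ is $\ge sy$, so $z<sz$ for all $z\in\Omega$. Also $s\Omega=\Omega(sy,s\xi)$. The projection $\Gamma_{s\Omega}(\theta\mathcal F)\to\Gamma_{s\Omega}(\mathcal F)$ is onto, since it is onto on each costalk. By Lemma 1(4) its kernel is ${}^s\Gamma_\Omega(\mathcal F)$. The source and target are free by induction, hence so is the kernel.

Now let $y$ be dominant, and take $\zeta$ from the proof of Lemma 3. The vectors $\xi-c\zeta$, for $c\ge0$, are admissible. After perturbing $\xi$, they cross walls one at a time, from the positive side to the negative. For large $c$ the module in question is the free module $\mathcal F_y$. By (2), (3) and induction, each earlier module is the kernel of a surjection from the next one to a free $A_y/(\omega_e)$-module. So all are free. ∎

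Let $h_y,c_y\in\mathbb N[t^{\pm1}]$ be the graded ranks of $\mathcal F_y$ and $C_y$, and let a bar denote $t\mapsto t^{-1}$. For $y<z=sy$, Proposition 1 gives the ranks for $\theta\mathcal F$:
$$h^\theta_z=th^\theta_y=h_y+th_z,\qquad c^\theta_z=t^{-1}c^\theta_y=c_y+t^{-1}c_z.\tag{4}$$
At a vertex fixed by $s$, both ranks are multiplied by $t+t^{-1}$.

**Proposition 3.** *For pure $\mathcal F$ and any choices in* (R2),
$$h_y=\sum_z t^{l(z)-l(y)}R_{y,z}(t^{-2})\,c_z.$$

*Proof.* For dominant $y$, the filtration by costalks gives
$$h_y=\sum_{z\supseteq y}t^{l(y)-l(z)}(1-t^2)^{\dim z-\dim y}c_z,\tag{5}$$
which is (R1). If $y<sy$, then $h_y=h^\theta_{sy}-th_{sy}$. Now $c^\theta_w-tc_w$ equals $c_{sw}$, or $c_{sw}+(t^{-1}-t)c_w$, or $t^{-1}c_w$, according as $sw>w$, $sw<w$ or $sw=w$. Substituting in the formula at $sy$ gives (R2). ∎

## 5. Duality

Let $u_y$ and $f_y$ be the products of the reflection weights and of the facet weights at $y$. For a facet edge $y\to z$, let $\kappa_{yz}$ be the product of the roots, positive or negative, that are orthogonal to $y$ and positive on the relative interior of $z$. These roots are external for $z$. Equally many come from each factor.

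**Definition 4.** A *form* on a pure sheaf is a family of symmetric $A_y$-bilinear maps $\{\,,\}_y:\mathcal F_y\times\mathcal F_y\to f_y^{-1}A_y$ with two properties. First, $\langle a,b\rangle_y:=u_y^{-1}\{a,b\}_y$ is homogeneous of degree $|a|+|b|$. Second, on the wall of each edge $y\to z$,
$$\begin{aligned}\{a,b\}_y&=\{\rho a,\rho b\}_z&&\text{for a reflection edge},\\ \omega_{yz}\{a,b\}_y&=\kappa_{yz}^{-1}\{\rho a,\rho b\}_z&&\text{for a facet edge}.\end{aligned}\tag{6}$$

By Lemma 1(1) the restrictions in (6) are defined. By Lemma 1(2), $l(y)+\frac12\deg u_y$ is $\dim y$ plus the number of positive roots not orthogonal to $y$, so (6) is homogeneous.

The function $\langle a,b\rangle_y$ has at most simple poles. They lie on the walls, with residues that are non-zero rational multiples of $\langle\rho a,\rho b\rangle_z$. Hence $\langle C_y,\mathcal F_y\rangle_y\subseteq A_y$. The form is *perfect* at $y$ if this makes $C_y$ the dual of $\mathcal F_y$. In that case $c_y=\bar h_y$, and $\langle\,,\rangle_y$ is non-degenerate at every point off the walls.

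A form on $\mathcal F$ gives one on $\theta\mathcal F$:
$$\{(a,b),(a',b')\}^\theta_y=\alpha^{-1}\big(\{a,a'\}_y-s\{b,b'\}_{sy}\big).\tag{7}$$
The bracket on the right vanishes on $\alpha=0$, so division is allowed. The expression is $s$-invariant, which gives (6) on the edges $y\to sy$. On the other edges (6) holds term by term. If the original form is perfect at $y$ and $sy$, then (7) is generically non-degenerate and $c^\theta_y=\overline{h^\theta_y}$ by (4). So (7) is perfect at $y$.

**Proposition 4.** *Let $\mathcal F$ be pure, with a perfect form on the vertices of length greater than $l(y)$. Then* (a) *there is a $\{\,,\}_y$ satisfying Definition 4, and* (b) *it induces an isomorphism from $N_y=\mathcal F_y/C_y$ to $N_y^\vee:=C_y^*/\mathcal F_y^*$.*

*Proof.* Given (a), the map in (b) is injective. For if $\langle a,\cdot\rangle_y$ has no residues, then every $\rho_ea$ vanishes. So (b) is equivalent to $h_y-c_y=\bar c_y-\bar h_y$.

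Suppose that $y<z=sy$. Formula (7) gives a perfect form on $\theta\mathcal F$ at the vertices longer than $z$. By induction it extends to $z$. Transport the extension by $s$ to a form $\beta$ on $(\theta\mathcal F)_y$. Choose a graded linear lift $a\mapsto\tilde a\in{}^s\mathcal F_z$ of $\rho_{yz}$, and put
$$\{a,b\}_y=\alpha\,\beta\big((a,\tilde a),(b,\tilde b)\big)+s\{\tilde a,\tilde b\}_z .$$
On the wall of $y\to z$ the first term vanishes. On every other wall the second term cancels the contribution of the second coordinates to the first. This proves (a). For (b), note that
$$h_z^\theta-c_z^\theta=(h_y-c_y)+(th_z-t^{-1}c_z).$$
The left side and the last bracket both change sign under the bar, and hence so does $h_y-c_y$.

Now let $y$ be dominant. Then $u_y=1$, and $N_y$ is the module of sections over $\{z\supsetneq y\}$. Let the edges leaving $y$ be $y\to z_i$, with weights $\omega_i$. For $a,b\in\mathcal F_y$, regarded as sections, put $r_i=\kappa_{yz_i}^{-1}\{a,b\}_{z_i}$.

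By Lemma 1(1), the factors of $\kappa_{yz_i}f_{z_i}$ are pairwise non-proportional on the wall $\omega_i=0$. Each vanishes where this wall meets another wall $\omega_j=0$, in one of the two ways below, and $j$ is unique by Lemma 1(5). We claim that $\omega_jr_i=\omega_ir_j$ on the intersection of any two walls.

- *$z_i$ and $z_j$ are facets of some $z'$.* If $\vartheta$ is the angle between the two weights, then $\omega_j\equiv\sin\vartheta\cdot\omega_{z_iz'}$ modulo $L_{z_i}$. So
$$\omega_jr_i=\sin\vartheta\,(\kappa_{yz_i}\kappa_{z_iz'})^{-1}\{a,b\}_{z'}.$$
Here $\kappa_{yz_i}\kappa_{z_iz'}$ is the product of the roots that are orthogonal to $y$ and positive at a generic point of $z'$ near $z_i$. Moving the point changes signs in partner pairs, so the product is the same for $j$.
- *$z_j=s_\gamma z_i$ for a factor $\gamma$ of $\kappa_{yz_i}$.* Then $\omega_j=\omega_i-c\gamma$ for some $c>0$. Writing $\kappa_{yz_i}=\gamma\kappa'$, we have $\kappa_{yz_j}=-\gamma\,s_\gamma(\kappa')$. By (6), both sides equal $-c\{a,b\}_{z_i}/\kappa'$.

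For any other pair both sides vanish, and the claim follows.

Thus the $r_if_y/\omega_i$ are polynomials on the walls that agree on their intersections. No three walls meet in codimension two, so they are the restrictions of one polynomial $g\in A_y$. Setting $\{a,b\}_y=g/f_y$ on a basis proves (a).

By Proposition 2, both $N_y$ and $N_y^\vee$ have projective dimension at most $1$. So the associated primes of the cokernel in (b) have height at most $2$. Localize at such a prime. It contains at most two of the weights, say $\omega_1$ and $\omega_2$.

Let $K_i\subseteq\mathcal F_{z_i}$ consist of the localized sections that vanish at the other $z_j$. We claim that $r_i$, which is $\langle\,,\rangle_{z_i}$ multiplied by $u_{z_i}/\kappa_{yz_i}$, makes $K_i$ the dual of $\mathcal F_{z_i}$. By (1), the ascents of $z_i$ are orthogonal to $y$, so they are factors of $\kappa_{yz_i}$ up to sign. If there is an edge $z_j\to z_i$ of weight $\gamma$, then locally $C_{z_i}=\mathcal F_{z_i}$ and $K_i=\gamma\mathcal F_{z_i}$, while the multiplier is $\gamma^{-1}$ times a unit. In all other cases $K_i=C_{z_i}$ locally, and the multiplier is a unit. This proves the claim.

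Comparing $0\to K_1\to N_y\to\mathcal F_{z_2}\to0$ with the dual of $0\to K_2\to N_y\to\mathcal F_{z_1}\to0$ now gives (b). If only one weight lies in the prime, omit the terms involving $z_2$. ∎

**Corollary 1.** *$\mathcal E^x$ has a perfect form with $\langle1,1\rangle_x=1$.*

*Proof.* Take $\{1,1\}_x=u_x$ and extend by Proposition 4. At $y<x$, the map $\mathcal E^x_y\to C_y^*$ lifts the isomorphism $N_y\to N_y^\vee$. Since $C_y\subseteq\mathfrak m\mathcal E_y^x$, both modules are minimal free covers, so the map is an isomorphism. ∎

We fix these forms. A morphism $\chi$ between sheaves with perfect forms preserves costalks, so it has an adjoint $\chi^*$ of the same degree at every stalk. By (6) and non-degeneracy on the walls, $\chi^*$ commutes with the $\rho_e$. It is therefore again a morphism.

## 6. Signatures and resolutions

### 6.1 Signatures

Let $\mathcal F$ be pure with a perfect form, and suppose that all its uncentred degrees are congruent to $D$ modulo $2$. For $\xi\in L_y^\perp$ off the walls, let $\mathrm{sg}_y(\xi)$ be the signature of $\langle\,,\rangle_y$ evaluated at $\xi$. It takes a constant value $\mathrm{sg}_y$ on the cone where all the weights are positive. With $i=\sqrt{-1}$, put $\pi_y=i^{D-l(y)}h_y(i)$.

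**Proposition 5.** *If $D-l(y)$ is odd, and $\mathrm{sg}_z=\pi_z$ whenever $l(z)>l(y)$, then $\mathrm{sg}_y=\pi_y$.*

*Proof.* Let $s$ be simple, and use $D+1$ for $\theta\mathcal F$. If $w<sw$, then (7) shows that $\theta\mathcal F$ has signature $\mathrm{sg}_w-\mathrm{sg}_{sw}$ at both $w$ and $sw$. If $w=sw$, the signature is $0$. By (4) the same rules hold for $\pi$. So when $y<sy$, the result for $\theta\mathcal F$ at $sy$ gives the result for $\mathcal F$ at $y$.

Next consider a wall-crossing as in (2), at any vertex $y$. Near $\xi_0$, choose a basis of $\mathcal F_y$ consisting of lifts of a basis of $\mathcal F_z$ together with elements of $C_y$. The Gram matrix becomes
$$\begin{pmatrix}G/\omega_{yz}&*\\ *&G'\end{pmatrix},$$
with $G$, $G'$ and the entries $*$ regular at $\xi_0$. Perfectness makes $G$ and $G'$ invertible there. By (6), $G(\xi_0)$ represents $\langle\,,\rangle_z$ multiplied by $u_z/(u_y\kappa_{yz})$.

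Both $u_y$ and $u_z$ are positive at $\xi_0$, by Lemma 3(2). As $\kappa_{yz}$ has an even number of factors, its sign at $\xi_0$ is given by the parity of the number of positive roots among them. That number is $k(p')-k(p_y)$ for a generic $p'\in z$ near $p_y$, so it has the parity of $l(z)-l(y)-1$.

Put $\epsilon_y(\xi)=(-1)^{D-l(y)}\mathrm{sg}_y(\xi)$. We have shown that $\epsilon_y(\xi_-)=\epsilon_y(\xi_+)+2\epsilon_z(\xi_0)$. Join $\xi_y$ to $\xi$ through admissible vectors, crossing one wall at a time. By (2) and induction,
$$\epsilon_y(\xi)=\sum_{z\in\Omega(y,\xi)}2^{\dim z-\dim y}(-1)^{D-l(z)}\mathrm{sg}_z .$$

Finally let $y$ be dominant, and take an admissible $\xi$ that is negative on all the weights. Comparing $\xi$ with $-\xi$, homogeneity gives $\epsilon_y(\xi)=\mathrm{sg}_y$. Therefore
$$\mathrm{sg}_y=\sum_{z\supseteq y}2^{\dim z-\dim y}(-1)^{D-l(z)}\mathrm{sg}_z.$$
Setting $t=i$ in (5), and using $c_z=\bar h_z$, gives the same equation for $\pi$. When $D-l(y)$ is odd, it determines the value at $y$ from the others. ∎

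### 6.2 Resolutions

Call a complex $K_\bullet$ of graded free $A_y$-modules *low* if $H_j(K_\bullet\otimes\mathbb R)$ vanishes in degrees greater than $j$, for all $j$. Here $\mathbb R=A_y/\mathfrak m$, and complexes vanish for $j<0$.

**Proposition 6.** *If all the costalks of a complex $G_\bullet$ of pure sheaves are low, then so are all its stalks.*

*Proof.* Suppose that $y<sy$, and let $G'_\bullet$ be the cone of $\eta:tG_\bullet\to\theta G_\bullet$. By Proposition 1, its stalk at $sy$ is quasi-isomorphic to the twisted stalk of $G_\bullet$ at $y$. So it suffices to check that its costalks are low.

At a vertex $w$ with $sw>w$ or $sw=w$, the costalk is quasi-isomorphic to ${}^sC_{sw}$ or $t^{-1}\,{}^sC_w$ respectively. If $sw<w$, it is an extension of ${}^sC_{sw}$, $t^{-1}C_w$, and $tC_w$ moved up one homological degree. All of these are low.

For dominant $y$, the stalk is filtered by the $t^{l(y)-l(z)}C_z$ with $z\supseteq y$. Taking the derived tensor product with $\mathbb R$ over $A_y$, instead of over $A_z$, introduces Koszul classes of homological degree $n$ and internal degree $2n$. Here $n\le\dim z-\dim y\le l(z)-l(y)$, so the bound is preserved. ∎

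Fix $x$. We construct a complex $\cdots\to G_2\xrightarrow{\partial_2}G_1\xrightarrow{\partial_1}G_0=\mathcal E^x$ whose costalks at all $y\ne x$ are exact. For $j\ge1$, the term $G_j$ will be a finite sum of sheaves $t^k\mathcal E^y$ with $y<x$.

Given $G_j$, run through the $y<x$ by decreasing length. Choose a minimal homogeneous generating set for the cycles in $C_y(G_j)$, modulo the image of the summands of $G_{j+1}$ already chosen. For each generator $c$, add a summand $t^{|c|}\mathcal E^y$ whose generator maps to $c$. This extends to a morphism into $G_j$ that is killed by $\partial_j$. Indeed, at each lower vertex the error is a map into the cycles of the costalk of $G_{j-1}$, and exactness there lets us correct it.

Let $g$ generate a summand $t^k\mathcal E^y$ of $G_j$, with $j\ge1$. Then $\partial g$ is a non-zero element of the costalk. By minimality, its coefficients on the summands indexed by $y$ lie in $\mathfrak m$. Hence $\partial g\in\mathfrak m(G_{j-1})_y$.

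**Proposition 7.** *Suppose that $\mathcal E^z_y$ is generated in negative degrees whenever $y<z<x$. Then every summand $t^k\mathcal E^y$ of $G_j$ has $k\le j$.*

*Proof.* Use descending induction on $y$, for all $j$ at once. Suppose that $k>j$. The generator $g$ is a cycle in $(G_j)_y\otimes\mathbb R$. The summands of $G_{j+1}$ indexed by $z>y$ have stalks at $y$ generated in degrees at most $j$, and those indexed by $y$ contribute only cycles. So $g$ is not a boundary, contrary to Proposition 6. ∎

## 7. The Hodge–Riemann relations

Consider a pure sheaf with a perfect form whose degrees at $y$ all have the same parity. Let $H$ be the fibre of its stalk at the point $\xi_y$. This is a real vector space with a non-degenerate form $\langle\,,\rangle$.

For $k$ of the given parity, let $F^k$ and $C^k$ be the images in $H$ of the degree $k$ parts of the stalk and costalk. These are increasing filtrations, and dual bases show that
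$$C^k=(F^{-k-2})^\perp.$$
Put $\Pi^m=F^{-m}\cap C^m$. These subspaces are pairwise orthogonal.

**Theorem 2.** *Let $y<x$ and $d=l(x)-l(y)$. For the sheaf $\mathcal E^x$ we have $H=\bigoplus_{m\ge1}\Pi^m$, and $(-1)^{(d-m)/2}\langle\,,\rangle$ is positive definite on $\Pi^m$.*

The conclusion implies that $F^{-m}=\bigoplus_{n\ge m}\Pi^n$ and $C^m=\bigoplus_{n\le m}\Pi^n$. So the stalk is generated in negative degrees and the costalk in positive degrees. It also gives $\mathrm{sg}_y=\pi_y$, with $D=l(x)$. A morphism of degree $1$ between sheaves with such decompositions maps $\Pi^m$ into $\Pi^{m-1}\oplus\Pi^{m+1}$.

*Proof.* We induct on $l(x)$, so that Proposition 7 applies to the complex $G_\bullet$. Multiplication by $\lambda=p_x\in L_x$ is an endomorphism of degree $2$ of every sheaf, and it kills $\mathcal E^x_x$. We prove the following for the vertices $y<x$, in order of decreasing length.

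- **(I)** The theorem holds at $y$.
- **(II)** For $j=1,2$, the part of $G_j$ indexed by $y$ is $t^j\mathcal E^y\otimes X_{j,y}$ for a vector space $X_{j,y}$. This space is zero unless $d-j$ is even, and it carries a definite form of sign $(-1)^{(d-j)/2}$.
- **(III)** With the product forms on these summands, at the vertex $y$ we have
$$\lambda=\partial_1\partial_1^*\ \text{ on }G_0,\qquad \lambda=\partial_1^*\partial_1+\partial_2\partial_2^*\ \text{ on }G_1.$$

In (III) and below we drop the shifts $t^j$ and give $\partial_1,\partial_2$ degree $1$. The identities hold trivially at the vertices that are not below $x$, and at $x$.

Fix $y$, and scale $\xi_y$ so that $\lambda(\xi_y)=1$. Let $G_j'$ be the sum of the summands of $G_j$ indexed by vertices $z>y$. Use the subscripts $0,1,2$ for the spaces attached to $G_0,G_1',G_2'$ at $y$. By induction $H_j=\bigoplus_{m\ge1}\Pi_j^m$ for $j=1,2$, and the form on $\Pi^m_j$ is definite of sign $(-1)^{(d-j-m)/2}$.

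Let $\phi^*:G_1'\to G_0$ and $\psi^*:G_2'\to G_1'$ be the components of $\partial_1$ and $\partial_2$, with adjoints $\phi$ and $\psi$. The degree $2$ morphisms
$$T_0=\lambda-\phi^*\phi,\qquad T_1=\lambda-\phi\phi^*-\psi^*\psi,\qquad\psi\phi$$
vanish above $y$. At $y$ they therefore map stalks into costalks.

The map $C_y(G_1)\to C_y(G_0)$ is onto. By Proposition 7, the summands of $G_1$ indexed by $y$ contribute generators of degree at most $1$. If $Y\subseteq H_0$ is the span of their images, then
$$C_0^k\subseteq\phi^*C_1^{k-1}+Y\ \text{ for all }k,\qquad Y\perp F_0^{-m}\ \text{ for }m\ge2.\tag{8}$$

*Step 1: hard Lefschetz.* Let $m\ge2$, and let $a$ lie in the radical $F_0^{-m}\cap C_0^{m-2}$ of the form on $F_0^{-m}$. Then $\phi a\in\Pi_1^{m-1}$. Since $T_0a\in C_0^{2-m}\subseteq C_0^{m-2}$, we have
$$\langle\phi a,\phi a\rangle=\langle a,a\rangle-\langle a,T_0a\rangle=0.$$
Definiteness gives $\phi a=0$. By (8), $a$ is then orthogonal to all of $H_0$, so $a=0$.

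Thus $H_0=F_0^{-m}\oplus C_0^{m-2}$ for $m\ge2$. Minimality of $\mathcal E^x$ gives $C_0^k\subseteq F_0^{k-2}$. Taking $m=2$ or $m=3$, we find that $H_0=F_0^{-2}$ or $H_0=F_0^{-1}$, according to the parity of $d$. Hence $H_0=\bigoplus_{m\ge1}\Pi_0^m$, and the form is non-degenerate on each summand.

All three costalks now lie in positive degrees. So $T_0$, $T_1$ and $\psi\phi$ kill every $\Pi^m$ with $m\ge2$.

*Step 2: the signs for $m\ge2$.* Put $[\,,]=(-1)^{(d-m)/2}\langle\,,\rangle$. This is positive definite on $\Pi_1^{m-1}$, and negative definite on $\Pi_1^{m+1}$ and $\Pi_2^m$. On $\Pi_0^m$ write $\phi=\phi_-+\phi_+$, with $\phi_\pm$ taking values in $\Pi_1^{m\pm1}$.

The map $\phi_-$ is injective. For if $\phi_-a=0$, then $\phi a\perp C_1^{m-1}$. By (8), $a$ is orthogonal to $C_0^m\supseteq\Pi_0^m$, so $a=0$.

We can therefore diagonalize $[\,,]$ on $\Pi_0^m$ with respect to the positive definite form $[\phi_-\cdot,\phi_-\cdot]$. Since $\phi^*\phi=1$ on $\Pi_0^m$,
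$$[a,a']=[\phi_-a,\phi_-a']+[\phi_+a,\phi_+a'].$$
So each basis vector $a$ has a scalar $\mu$ with $[\phi_+a,\phi_+a']=-\mu[a,a']$ for all $a'\in\Pi_0^m$. Suppose that $[a,a]<0$. From $(1+\mu)[a,a]=[\phi_-a,\phi_-a]>0$ we get $\mu<-1$.

Put $b=\phi_+a$. The vector $\phi^*b=a-\phi^*\phi_-a$ has no component in $\Pi_0^{m+2}$, so it lies in $\Pi_0^m$. Pairing with $\Pi_0^m$ gives $\phi^*b=-\mu a$. Similarly $\psi b=-\psi\phi_-a$ lies in $\Pi_2^m$, so $[\psi b,\psi b]\le0$. As $T_1b=0$, we obtain
$$-\mu[a,a]=[b,b]=[\phi^*b,\phi^*b]+[\psi b,\psi b]\le\mu^2[a,a].$$
Thus $\mu(\mu+1)[a,a]\ge0$, which is impossible when $\mu<-1$ and $[a,a]<0$. So $[\,,]$ is positive definite on $\Pi_0^m$.

*Step 3: the sign for $m=1$.* Here $d$ is odd. By Proposition 5, the signature of $H_0$ is $\sum_m(-1)^{(d-m)/2}\dim\Pi_0^m$. Step 2 accounts for all the terms with $m\ge3$. So $\Pi_0^1$ is definite of the required sign, and (I) is proved.

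*Step 4: (II) and (III) for odd $d$.* Put $\varepsilon=(-1)^{(d-1)/2}$. By Proposition 7 and (I), the summands of $G_1$ indexed by $y$ correspond to a basis $c_1,c_2,\dots$ of the degree $1$ part of $C_y(G_0)$. The lowest degree part of $C_y(G_1)$ is $X_{1,y}$, on which $\partial_1$ is injective. So by Proposition 7 and parity, $G_2$ has no summands indexed by $y$.

At $y$, the self-adjoint map $T_0$ is a symmetric tensor of degree $2$ in $C_y\otimes C_y$. Hence $T_0=\sum S_{ij}c_i\langle c_j,\cdot\rangle$ for a real symmetric matrix $S$. For $0\ne a\in\Pi_0^1$ we have $\phi a\in\Pi_1^2$, where the form has sign $-\varepsilon$. Therefore
$$\varepsilon\langle a,T_0a\rangle=\varepsilon\langle a,a\rangle-\varepsilon\langle\phi a,\phi a\rangle>0,$$
and $\varepsilon S$ is positive definite. Giving $X_{1,y}$ the form $S^{-1}$ yields (II) and the first identity of (III).

Now consider $T=\lambda-\partial_1^*\partial_1-\partial_2\partial_2^*$ at $y$. It is self-adjoint, takes values in the costalk, and satisfies $\partial_1T=0$. The generators of $(G_1')_y$ have degrees at most $-2$, so $T$ sends them into $X_{1,y}$. The map $\partial_1$ is injective on $A_y\otimes X_{1,y}$, so $T$ kills $(G_1')_y$. By self-adjointness the image of $T$ lies in $A_y\otimes X_{1,y}$, and hence $T=0$.

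*Step 5: (II) and (III) for even $d$.* Put $\varepsilon=(-1)^{(d-2)/2}$. By Proposition 7 and (I), $G_1$ has no summands indexed by $y$. The generators of $(G_0)_y$ have degrees at most $-2$, so $T_0=0$ at $y$. This is the first identity of (III), and it implies that $\phi^*T_1=0$ at $y$.

The summands of $G_2$ indexed by $y$ correspond to a basis $c_1,c_2,\dots$ of the kernel $K$ of $\phi^*$ on the degree $1$ part of $C_y(G_1')$. As before, $T_1$ is a symmetric tensor of degree $2$. It is killed by $\phi^*$, so $T_1=\sum S_{ij}c_i\langle c_j,\cdot\rangle$ with $S$ real and symmetric.

For $0\ne a\in K\subseteq\Pi_1^1$ we have $\psi a\in\Pi_2^2$, where the form has sign $-\varepsilon$. Therefore
$$\varepsilon\langle a,T_1a\rangle=\varepsilon\langle a,a\rangle-\varepsilon\langle\psi a,\psi a\rangle>0.$$
So $\varepsilon S$ is positive definite. Giving $X_{2,y}$ the form $S^{-1}$ yields (II) and the second identity of (III). This completes the induction. ∎

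*Proof of Theorem 1.* The matrices $(h_y(\mathcal E^x))$ and $(c_y(\mathcal E^x))$ are unitriangular for the order $\le$. So Proposition 3 determines the $R_{y,z}$ independently of all choices, and shows that they vanish unless $y\le z$.

Define $P_{y,x}$ by
$$h_y(\mathcal E^x)=t^{l(y)-l(x)}P_{y,x}(t^2).$$
Its coefficients are non-negative, and Theorem 2 gives the degree bound. Proposition 3, together with $c_y=\bar h_y$, gives the functional equation at $q=t^{-2}$. That equation and the degree bound determine $P_{y,x}$ by descending induction on $y$.

Part (2) holds because the $\rho_e$ are onto. Every costalk at $y<x$ lies in uncentred degrees greater than $-l(x)$. So the global sections of $\mathcal E^x$ begin in degree $-l(x)$, with a one-dimensional space. Since they map onto each stalk, $P_{y,x}$ is a polynomial with constant term at most $1$. By (2) the constant term is exactly $1$, proving (1).

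For (3), we claim that every summand $t^k\mathcal E^y$ of $G_j$ has $k=j$. Proposition 7 gives $k\le j$. The generator maps to a non-zero element of $C_y(G_{j-1})$ with no unit coefficient on a summand indexed by $y$. Theorem 2 and induction on $j$ therefore give $k\ge j$.

Let $n_{j,z}$ be the multiplicity of $t^j\mathcal E^z$ in $G_j$, which vanishes unless $j\equiv l(x)-l(z)$ modulo $2$. Taking Euler characteristics of the costalks of $G_\bullet$ gives
$$\sum_zP_{y,z}\,(-1)^{l(x)-l(z)}Q_{z,x}=\delta_{y,x},\qquad Q_{z,x}=\sum_jn_{j,z}\,q^{(l(x)-l(z)-j)/2}.$$
This proves (3). ∎

## 8. Complements

### 8.1 The Kazhdan–Lusztig basis

On the free $\mathbb Z[t^{\pm1}]$-module with basis $\{\mathbf H_y\}_{y\in M}$, let the Kazhdan–Lusztig generator $\mathbf C_s$ act in the usual way. It sends $\mathbf H_y$ to
$$\mathbf H_{sy}+t\mathbf H_y,\qquad \mathbf H_{sy}+t^{-1}\mathbf H_y,\qquad\text{or}\qquad(t+t^{-1})\mathbf H_y,$$
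according as $sy>y$, $sy<y$ or $sy=y$. Put $\mathbf C_x=\sum_yt^{l(x)-l(y)}P_{y,x}(t^{-2})\mathbf H_y$.

**Corollary 2.** *For every simple reflection $s$, on either side, $\mathbf C_s\mathbf C_x$ is a combination of the $\mathbf C_z$ with coefficients in $\mathbb N[t^{\pm1}]$.*

*Proof.* By (4), this element records the costalks of $\theta\mathcal E^x$. So it suffices to show that a pure sheaf $\mathcal F$ is a sum of shifted sheaves $\mathcal E^z$. Take $z$ maximal in its support. A rank one summand of $\mathcal F_z$ extends to morphisms $t^k\mathcal E^z\to\mathcal F\to t^k\mathcal E^z$. Their composite is the identity at $z$, hence an automorphism by minimality. Split off this summand and repeat. ∎

### 8.2 Geometry

This subsection is commentary, and nothing above depends on it. When $\sigma$ is the cone of a reductive monoid with zero, $M$ is its Renner monoid [EF, §7] and $l(x)=\dim BxB$. Rules (R1) and (R2) are modelled on counting the $\mathbb F_q$-points of $BzB$ in a transverse slice at $y$. This is the setting in which polynomials satisfying the equation of Theorem 1 compute local intersection cohomology [KL2, Pr].

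For any pointed $\sigma$, the role of the Poincaré polynomial of the projectivized orbit closure is played by
$$\frac{1}{q-1}\sum_{0<z\le x}R_{0,z}P_{z,x}=\frac{q^{l(x)}P_{0,x}(q^{-1})-P_{0,x}(q)}{q-1}.$$
By Theorem 1 it is symmetric and unimodal, whether or not a variety exists.

### 8.3 Infinite groups

Our inductions begin at the dominant elements, and these need not exist when $W$ is infinite. We therefore do not recover [EW] for infinite Coxeter groups, and we leave the corresponding monoids open.
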